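\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Cutoff for Random Generators in Every Finite Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\maketitle

\begin{abstract}
We prove that the random walk on a finite group~$G$ driven by $k$ random
generators exhibits cutoff with high probability, whenever
$k-\log_2|G|\to\infty$ and $\log k=o(\log|G|)$. No assumption is made
on~$G$. This proves the cutoff conjecture of Aldous and Diaconis (1985),
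which concerns $k\gg\log|G|$, and extends it down to the smallest~$k$ for
which it can hold in all groups. For $k$ polylogarithmic in~$|G|$, cutoff
had been known for abelian groups and for special families of nonabelian
groups.

We also prove Wilson's conjecture (1997) that $\Z_2^d$ is asymptotically
the slowest to mix among all groups of order at most~$2^d$. This had been
known for nilpotent groups. The proofs share two ideas with Cooperman's
Fibonacci cube algorithm: a random word in the generators can serve as a
new generator, and each random generator contracts an $\ell^2$ norm.
\end{abstract}

\section{Introduction}

A random walk exhibits \emph{cutoff} if its distance from the uniform
distribution falls from nearly~1 to nearly~0 in a period that is
negligible compared with the mixing time. Aldous and
Diaconis~\cite{AD85} conjectured that on finite groups this is the typical
behavior. In the formulation recorded in~\cite{HOT21}, the walk driven by
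$k$ random elements of any group~$G$ should exhibit cutoff when
$k\gg\log|G|$ and $\log k\ll\log|G|$.

The difficult range is $k=(\log|G|)^{O(1)}$. There the mixing time depends
on the structure of~$G$, and earlier proofs had to compute it for one
family of groups at a time. This paper proves cutoff for all groups
without computing the mixing time. The main result is
Theorem~\ref{thm:main}. A second result, Theorem~\ref{thm:wilson}, gives
the sharp upper bound on the mixing time that was conjectured by
Wilson~\cite{Wil97}.

Let $S=(S_1,\ldots,S_k)$ be independent uniform elements of~$G$. The walk
starts at the identity. At each step, the \emph{directed} walk is
multiplied on the right by a uniformly chosen~$S_j$, and the
\emph{undirected} walk by a uniformly chosen~$S_j^{\pm1}$. All statements
below hold for both walks. Given~$S$, let $\mu_{S,m}$ be the distribution
after $m$ steps, and let $\tv_S(m)$ be its total variation distance from
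uniform. The walk in \emph{continuous time} takes a Poisson number of
steps with mean~$t$, and for it we write $\mu^c_{S,t}$ and $\tv^c_S(t)$.
Both distances are non-increasing in time.

Logarithms are natural unless a base is shown, and $n=\log|G|$ throughout.
Asymptotic statements refer to an arbitrary sequence of pairs $(G,k)$ with
\begin{equation}\label{eq:range}
 k-\log_2|G|\to\infty\qquad\text{and}\qquad\log k=o(\log|G|).
\end{equation}
\emph{With high probability} means with probability tending to~1. The
first condition cannot be weakened in a statement about all groups: if
$k-d$ is bounded above, then $k$ random elements fail to generate $\Z_2^d$
with probability bounded away from~0. The second condition makes the
mixing time tend to infinity.

\begin{definition}
There is \emph{cutoff at time~$\tau$}, where $\tau=\tau(G,k)\to\infty$, if
for every fixed $0<\eps<1$,
\[
 \tv_S(\lfloor(1-\eps)\tau\rfloor)\to1\qquad\text{and}\qquad
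 \tv_S(\lceil(1+\eps)\tau\rceil)\to0
\]
in probability, and the same holds for $\tv^c_S$. We write $t_*(G,k)$ for
the least~$m$ with $\E\tv_S(m)\le1/2$.
\end{definition}

We show that there is cutoff at $t_*(G,k)$ under~\eqref{eq:range}, and
that $t_*(G,k)\le(1+o(1))\,t_*(\Z_2^d,k)$ whenever $|G|\le2^d$.

\subsection{Previous work}

For $k\gg n$, the arguments of Dou and Hildebrand~\cite{DH96} and
Roichman~\cite{Roi96} bound the mixing time of every group by
$(1+o(1))\,n/\log(k/n)$. Counting words gives the lower bound
$(1-o(1))\,n/\log k$. The two agree when $\log k\gg\log n$, which settles
the conjecture in that range. Hildebrand showed that the upper bound is
sharp for abelian groups. See the survey~\cite{Hil05}, and Pak~\cite{Pak99}
for bounds with $k$ of order~$n$. Wilson~\cite{Wil97} determined the
mixing time for~$\Z_2^d$ and conjectured that no group of at most the same
order is slower.

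The closest earlier work is by Hermon and Olesker-Taylor.
In~\cite{HOT21} they proved cutoff for abelian groups over essentially the
whole range of diverging~$k$, and they proved Wilson's conjecture for
nilpotent groups. In~\cite{HOT19} they proved cutoff for groups of
unitriangular matrices. Aldous and Diaconis had also suggested that the
cutoff time depends only on $k$ and~$|G|$, and those groups show that this
further assertion is false. Hermon and Huang~\cite{HH24} treated nilpotent
groups under restrictions on rank and class. Dihedral groups have also
been treated (see~\cite{HOT19}), and \cite{BHS26} is recent work on
abelian groups. To our knowledge, both conjectures have remained open for
general groups.

Salez~\cite{Sal24} showed that cutoff follows from a spectral gap together
with a suitable bound on the variance of $-\log\mu_{S,m}(X)$, where $X$ is
the position of the walk. He obtained such bounds from nonnegative
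curvature, which walks on nonabelian groups need not have. We use his
passage from variance to cutoff. Our contribution is a variance bound
valid in every group.

Parts of our argument resemble the Fibonacci cube algorithm of
Cooperman~\cite{Coo02} for producing random group elements (see also
Dixon~\cite{Dix08}, and Erd\H{o}s and R\'enyi~\cite{ER65} for random
cubes). That algorithm promotes random words in its current generators to
new generators. Its analysis follows an $\ell^2$ norm one generator at a
time, and it splits a distribution into a convenient part and a remainder.
These ideas have analogues here, but no theorem of~\cite{Coo02} is assumed.

\subsection{Outline of contents}

Section~\ref{sec:prelim} collects notation and standard inequalities.
Section~\ref{sec:contraction} shows that one random generator contracts
the $\ell^2$ norm by a definite factor in every irreducible representation
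other than the sign characters. This yields a spectral gap in those
representations as soon as $k\ge\log_2|G|$.

Section~\ref{sec:subwords} contains the main new argument. We cut the word
followed by the walk into short blocks, each containing a generator that
is used nowhere else. The values of the blocks can then replace those
generators, and the new generators are again independent and uniform. In
these coordinates, a change in the middle of the word can be made without
moving the endpoint. The result is Theorem~\ref{thm:variance}, which says
that $-\log\mu_{S,m}(X)$ has variance $O(m\log^4k)$ when $m=O(k)$.

Section~\ref{sec:upper} proves upper bounds on the mixing time.
Section~\ref{sec:cutoff} proves cutoff, and Section~\ref{sec:wilson}
proves Wilson's conjecture. A reader interested only in cutoff needs
nothing from Section~\ref{sec:upper} beyond Lemma~\ref{lem:many}.

\section{Preliminaries}
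\label{sec:prelim}

\subsection{Random words and entropy}

The \emph{letters} are $x_1,\ldots,x_k$ for the directed walk, and
$x_1^{\pm1},\ldots,x_k^{\pm1}$ for the undirected walk. The \emph{index}
of $x_j^{\pm1}$ is~$j$. Words are not reduced. If $W$ is a uniform word of
length~$m$, independent of~$S$, then its value $W(S)$ has conditional
distribution $\mu_{S,m}$. In continuous time $t=\lambda k$, the numbers of
occurrences of the $k$ indices are independent Poisson variables with
mean~$\lambda$. Given these numbers, the order of the letters is uniform.

We write $x_+=\max(x,0)$, and $\E(Z;\,A)$ for the expectation of $Z$ times
the indicator of the event~$A$.

\begin{theorem}[Efron--Stein inequality {\cite[Theorem~3.1]{BLM13}}]
\label{thm:es}
Let $Z$ be a square-integrable function of finitely many independent
random variables. Let $Z^{(j)}$ be its value after the $j$-th variable is
replaced by an independent copy. Then
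$\Var Z\le\sum_j\E(Z-Z^{(j)})_+^2$.
\end{theorem}

\begin{definition}
Let $\eta(x)=-x\log x$, and let
\[
 h(\lambda)=\eta\Bigl(\frac{1-e^{-2\lambda}}2\Bigr)
           +\eta\Bigl(\frac{1+e^{-2\lambda}}2\Bigr).
\]
This is the entropy of the parity of a Poisson variable with
mean~$\lambda$. It increases from 0 to $\log2$. For $1<N<2^k$,
\emph{Wilson's time} is $T(k,N)=k\,h^{-1}((\log N)/k)$.
\end{definition}

We have $h(\lambda)\sim\lambda\log(1/\lambda)$ as $\lambda\to0$, and
$\log2-h(\lambda)\sim e^{-4\lambda}/2$ as $\lambda\to\infty$. Hence
\begin{equation}\label{eq:T}
 T(k,|G|)\sim
 \begin{cases}
  n/\log(k/n)&\text{if }n/k\to0,\\[2pt]
  k\,h^{-1}(\alpha)&\text{if }n/k\to\alpha\in(0,\log2),\\[2pt]
  \dfrac k4\log\dfrac{k}{k-\log_2|G|}&\text{if }n/k\to\log2.
 \end{cases}
\end{equation}

\subsection{The $\ell^2$ norm}

The symbol $\pi$ denotes an irreducible unitary representation of~$G$, of
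degree~$d_\pi$. For a function $\nu$ on~$G$, let
$\norm{\nu}^2=\sum_g|\nu(g)|^2$ and $\hat\nu(\pi)=\sum_g\nu(g)\pi(g)$.
Plancherel's formula reads
$|G|\,\norm\nu^2=\sum_\pi d_\pi\norm{\hat\nu(\pi)}_\HS^2$.

A \emph{sign character} is a homomorphism $G\to\{\pm1\}$, possibly
trivial. Let $G^2$ be the subgroup generated by the squares, and define
$b$ by $G/G^2\cong\Z_2^b$. The $2^b$ sign characters are exactly the
irreducible representations that are trivial on~$G^2$.

\begin{lemma}[decomposition]
\label{lem:decomp}
Let $H$ be a normal subgroup of~$G$, and let $P_H$ average a function over
each coset of~$H$. Let $\mu$ be a probability distribution, and let
$0\le\nu\le\mu$ have total mass $1-\delta$. Then
\[
 \norm{\mu-P_H\mu}_1\le2\delta+
 \Bigl(\sum_{\pi\text{ nontrivial on }H}
       d_\pi\norm{\hat\nu(\pi)}_\HS^2\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Since $P_H$ contracts $\ell^1$, the part $\mu-\nu$ contributes at
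most~$2\delta$. The transform of $\nu-P_H\nu$ is $\hat\nu(\pi)$ if $\pi$
is nontrivial on~$H$, and 0 otherwise. Apply the Cauchy--Schwarz
inequality and Plancherel's formula.
\end{proof}

For $H=G$, the left side is twice the distance from uniform. We often
obtain $\nu$ by keeping only the words in a set of \emph{typical} words.
In that case, for independent copies $W,W'$ of the random word,
\begin{equation}\label{eq:second}
 \E\norm{\hat\nu(\pi)}_\HS^2
 =\E\bigl(\Tr\pi(W(S)W'(S)^{-1});\ W\text{ and }W'\text{ typical}\bigr).
\end{equation}

\begin{theorem}[trace inequalities {\cite[Section~IX.3]{Bha97}}]
\label{thm:trace}
For Hermitian matrices $A$ and~$B$, $\Tr e^{A+B}\le\Tr(e^Ae^B)$
(Golden--Thompson). For any square matrix~$A$,
$\norm{e^A}_\HS^2\le\Tr e^{A+A^*}$.
\end{theorem}

\section{Contraction of the $\ell^2$ norm by a random generator}
\label{sec:contraction}

In a cube, a new generator is attached at one end of the word. In a walk,
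its occurrences are scattered through the word. The Golden--Thompson
inequality still lets us account for one generator at a time. This use of
it goes back to Ahlswede and Winter~\cite{AW02}, and it underlies the
proofs of the Alon--Roichman theorem~\cite{AR94} in~\cite{LR04,CM08}. We
need a better constant than the one that holds for sign characters.

Fix~$\pi$, and write $C(g)=(\pi(g)+\pi(g)^*)/2$. Define
\[
 c(\lambda)=\tfrac37+\tfrac47e^{-7\lambda/2}.
\]

\begin{lemma}
\label{lem:contract}
Suppose $\pi$ is not a sign character. Let $U_1,\ldots,U_r$ be independent
and uniform on~$G$, and let $\lambda>0$. Then
\[
 \E\Tr\exp\Bigl(2\lambda\sum_{j=1}^r(C(U_j)-I)\Bigr)
 \le d_\pi\,c(\lambda)^r.
\]
\end{lemma}
\begin{proof}
Let $U$ be uniform, and let $f(x)=e^{2\lambda(x-1)}$. The matrix
$\E f(C(U))$ commutes with $\pi(G)$. It is therefore the scalar
$\int f\,d\sigma$, where $\sigma$ is the distribution of a uniformly
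chosen eigenvalue of~$C(U)$. The measure $\sigma$ is supported on
$[-1,1]$ and has mean~0. Its second moment is $1/2+\iota/(2d_\pi)$, where
$\iota=\E\Tr\pi(U^2)\in\{0,\pm1\}$ is the Frobenius--Schur indicator. If
$d_\pi=1$ then $\iota=0$. So the second moment is always at most~$3/4$.

Let $q$ be the quadratic that is tangent to $f$ at $-3/4$ and equals $f$
at~1. Since $f'''>0$, we have $f\le q$ on $[-1,1]$. Since $f''>0$, the
leading coefficient of $q$ is positive. The measure with mass $3/7$ at~1
and mass $4/7$ at $-3/4$ has mean~0 and second moment~$3/4$. Hence
\[
 \int f\,d\sigma\le\int q\,d\sigma
 \le\tfrac37q(1)+\tfrac47q(-\tfrac34)=c(\lambda).
\]
Theorem~\ref{thm:trace} now gives
$\E\Tr e^{A+2\lambda(C(U)-I)}\le c(\lambda)\Tr e^A$ for every fixed
Hermitian~$A$. Apply this to $U_r,\ldots,U_1$ in turn.
\end{proof}

\begin{theorem}
\label{thm:gap}
Assume~\eqref{eq:range}. With high probability,
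$\norm{\hat\mu_{S,1}(\pi)}_\op\le1-1/80$ for every $\pi$ that is not a
sign character. If also $k-b\ge\beta k$ for a fixed $\beta>0$, then there
is a constant $\gamma>0$ such that, with high probability,
$\norm{\hat\mu_{S,1}(\pi)}_\op\le1-\gamma$ for every nontrivial~$\pi$.
\end{theorem}
\begin{proof}
It suffices to bound $A=k^{-1}\sum_j\pi(S_j)$, since the matrix of the
undirected walk is $(A+A^*)/2$. For each~$i$, the elements $S_i^{-1}S_j$
with $j\ne i$ are independent and uniform. Put
$L_i=\sum_{j\ne i}(I-C(S_i^{-1}S_j))$. Suppose $\pi$ is not a sign
character. By Lemma~\ref{lem:contract} with $\lambda=1$ and Markov's
inequality, $L_i$ has an eigenvalue at most $k/40$ with probability at
most $d_\pi e^{k/20}c(1)^{k-1}$.

Now $c(1)<0.45$, $\sum_\pi d_\pi\le|G|\le2^k$, and $0.9\,e^{1/20}<0.95$.
So with high probability there is no such eigenvalue for any $i$ and any
such~$\pi$. In that case every unit vector $v$ satisfies
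\[
 1-\norm{Av}^2=k^{-2}\sum_i\langle v,L_iv\rangle\ge1/40,
\]
which proves the first claim.

For a nontrivial sign character, $A$ is an average of $k$ independent fair
signs. If $\gamma$ is small in terms of~$\beta$, then
$\Pr(|A|>1-\gamma)\le2\cdot2^{-(1-\beta/2)k}$. There are at most
$2^{(1-\beta)k}$ such characters, so the second claim follows.
\end{proof}

\section{Subwords as new generators}
\label{sec:subwords}

In this section $G$ is any finite group, $k\ge2$, and $m\ge1$. Let $W$ be
a uniform word of length~$m$, let $X=W(S)$, and abbreviate $\mu_{S,m}$
to~$\mu_S$. We study the \emph{information}
\[
 \ell_m=\ell(S,W)=-\log\mu_S(W(S)).
\]
Its variance is taken over both $S$ and~$W$.

The first lemma compares two generating tuples. It says that the
information is unlikely to drop by much if the second tuple can be
computed from the first with only a short description of part of~$W$.

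\begin{lemma}[comparison]
\label{lem:compare}
Let $U$ be a random variable independent of $(S,W)$. Let $D$ be a function
of $(S,W,U)$ whose values are finite strings over an alphabet of $4k+1$
symbols. Let $S'\in G^k$ and $Y\in G$ be functions of $(S,U,D)$, and put
$\Delta=\log\mu_{S'}(XY)-\log\mu_S(X)$. Then
\begin{align}
 \E(e^\Delta;\ D\text{ is empty})&\le1,\label{eq:empty}\\
 \E(\Delta_+^2;\ D\text{ is nonempty})
   &\le2/k+2\log^2(10k^2)\,\E|D|^2.\label{eq:nonempty}
\end{align}
\end{lemma}
\begin{proof}
Fix a string~$\delta$. On the event $D=\delta$, the pair $(S',Y)$ agrees
with a function $(S'_\delta,Y_\delta)$ of $(S,U)$ alone. Given $(S,U)$,
the element $X$ has distribution~$\mu_S$. Therefore
\[
 \E(e^\Delta;\ D=\delta)
 \le\E\frac{\mu_{S'_\delta}(XY_\delta)}{\mu_S(X)}
 \le\E\sum_{g\in G}\mu_{S'_\delta}(gY_\delta)=1.
\]
This proves~\eqref{eq:empty}. Put $Z=\Delta-|D|\log(10k^2)$. Summing over
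nonempty strings gives
\[
 \E(e^Z;\ D\text{ is nonempty})
 \le\sum_{i\ge1}\Bigl(\frac{4k+1}{10k^2}\Bigr)^i\le\frac1k.
\]
Finally, $Z_+^2\le e^Z$ and
$\Delta_+^2\le2Z_+^2+2|D|^2\log^2(10k^2)$.
\end{proof}

\begin{definition}
Let $N_j$ be the number of letters of $W$ with index~$j$. A \emph{single}
is a position of $W$ whose index $j$ has $N_j=1$. Let $\Lambda$ be the
least integer $L\le m+1$ such that every $L$ consecutive positions of $W$
include at least three singles. (For $L=m+1$ the condition is vacuous.)
\end{definition}

\begin{lemma}
\label{lem:singles}
If $m\le\lambda_0k$, then
$\E\bigl(\Lambda^2\sum_jN_j^2\bigr)=O(m\log^2k)$. The implied constant
depends only on~$\lambda_0$.
\end{lemma}
\begin{proof}
We may assume $k$ is large. Let $L=\lceil a\log k\rceil$ for a large
constant $a=a(\lambda_0)$. We claim that $\Pr(\Lambda>L)=O(k^{-9})$. This
is trivial if $L>m$. Otherwise fix an interval $J$ of $L$ positions.

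Call an index \emph{free} if it does not occur outside~$J$. The expected
number of free indices is at least $k(1-1/k)^m\ge ke^{-2\lambda_0}$, and
changing one letter changes the number by at most~1. By the bounded
differences inequality~\cite[Theorem~6.2]{BLM13}, there are at least
$ke^{-2\lambda_0}/2$ free indices, except with probability
$e^{-\Omega(k)}$. Given this, Chernoff's bound shows for large~$a$ that at
least 30 positions of $J$ carry free indices, except with
probability~$k^{-10}$.

Each position of $J$ repeats the index of an earlier position of $J$ with
conditional probability at most $L/k$. So there are more than 10 such
repeats with probability at most $(L^2/k)^{11}=O(k^{-10})$. Ten repeats
involve at most 20 positions. Hence $J$ contains at least 10 singles,
except with probability $O(k^{-10})$. A union bound over $J$ proves the
claim.

Since $\E\sum_jN_j^2\le m(1+\lambda_0)$, the expectation in the lemma is
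at most $L^2m(1+\lambda_0)+(m+1)^2m^2\,O(k^{-9})$.
\end{proof}

\begin{theorem}
\label{thm:variance}
For every $\lambda_0>0$ there is a constant $a$ such that, for every
finite group, every $k\ge2$ and every $1\le m\le\lambda_0k$,
\[
 \Var\ell_m\le a\,m\log^4k.
\]
\end{theorem}
\begin{proof}
Let $\phi(W)=\E(\ell_m\mid W)$. Then
$\Var\ell_m=\E\Var(\ell_m\mid W)+\Var\phi(W)$, and we bound the two terms
separately. The symbols used in descriptions are the letters, a marked
copy of each letter, and a separator. So $4k+1$ symbols suffice.

\paragraph{Step 1: new coordinates.}
Fix $W$, and let it have $r$ singles. If $r\ge1$, cut $W$ just after each
single except the last. This gives $r$ blocks. The $i$-th block has the
form $u_i\,x_{j_i}^{\pm1}\,v_i$, where $x_{j_i}^{\pm1}$ is a single and
the words $u_i,v_i$ contain no singles. If $r=0$, regard $W$ as one block.
In both cases every block has length less than~$\Lambda$.

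For $1\le i\le r$, let $Y_i$ be the value of the $i$-th block at~$S$.
Define
\[
 Z_j=\begin{cases}
  Y_1Y_2\cdots Y_i&\text{if }j=j_i,\\
  S_j&\text{if }j\notin\{j_1,\ldots,j_r\}.
 \end{cases}
\]
From $Z=(Z_1,\ldots,Z_k)$ one recovers each of $Y_i$, $u_i(S)$ and
$v_i(S)$, and hence each~$S_{j_i}$. So $S\mapsto Z$ is a bijection
of~$G^k$. Given~$W$, the coordinates $Z_j$ are therefore independent and
uniform. If $r\ge1$, the endpoint $X$ is the coordinate~$Z_{j_r}$.

\paragraph{Step 2: resampling a coordinate.}
Let $U$ be uniform on $G$ and independent of $(S,W)$. Fix~$j$, and let
$S^{(j)}$ be the tuple obtained when $Z_j$ is replaced by $Z_jU$ and the
other coordinates are kept. Put $\Delta_j=\ell(S,W)-\ell(S^{(j)},W)$. By
Theorem~\ref{thm:es},
\[
 \E\Var(\ell_m\mid W)\le\sum_j\E(\Delta_j)_+^2.
\]
We define a list $D_j$ of blocks, written with their singles marked and
with separators. In each case, $(S,U,D_j)$ determines both $S^{(j)}$ and
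an element $Y$ with $W(S^{(j)})=XY$.
\begin{enumerate}
\item If $N_j=0$, then $D_j$ is empty. Only $S_j$ changes, to $S_jU$, and
 $Y=1$.
\item If $j=j_i$ with $i<r$, then $D_j$ lists blocks $i$ and $i+1$. Their
 values become $Y_iU$ and $U^{-1}Y_{i+1}$. This determines the new
 generators at the two marked letters. No other generator changes, and
 $Y=1$.
\item If $j=j_r$, then $D_j$ lists block~$r$. Its value becomes $Y_rU$.
 Only $S_j$ changes, and $Y=U$.
\item If $N_j\ge2$ and $r\ge1$, then $D_j$ lists the blocks in which $j$
 occurs. The generator $S_j$ becomes $S_jU$. In each listed block, the
 marked generator changes so that the block keeps its value. Here $Y=1$.
\item If $N_j\ge2$ and $r=0$, then $D_j$ lists the one block~$W$. Only
 $S_j$ changes, to $S_jU$, and $Y=W(S)^{-1}W(S^{(j)})$.
\end{enumerate}
Since $j$ is fixed, the string $D_j$ shows which case applies. So
Lemma~\ref{lem:compare} applies with $\Delta=\Delta_j$. Moreover
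$|D_j|\le2\Lambda N_j$.

The event $N_j=0$ depends only on~$W$. Given~$W$, the pair $(S,S^{(j)})$
is exchangeable, so $\Delta_j$ has a symmetric distribution. Using
$x^2/2\le\cosh x-1$ and~\eqref{eq:empty}, we get
\[
 \E\bigl((\Delta_j)_+^2;\ N_j=0\bigr)
 \le\E\bigl(e^{\Delta_j}-1;\ N_j=0\bigr)\le\Pr(N_j>0)\le m/k.
\]
Adding~\eqref{eq:nonempty} and summing over~$j$ gives
\[
 \E\Var(\ell_m\mid W)
 \le m+2+8\log^2(10k^2)\,\E\Bigl(\Lambda^2\sum_jN_j^2\Bigr).
\]
By Lemma~\ref{lem:singles}, this is $O(m\log^4k)$.

\paragraph{Step 3: resampling a letter.}
Fix a position~$p$. Now let $U$ be an independent uniform letter, and let
$W'$ be $W$ with its $p$-th letter replaced by~$U$. Let $p'\ne p$ be the
nearest single of $W$ whose index differs from that of~$U$, taking the
left one in case of a tie.

Suppose $p'$ exists, and let $j$ be its index. Then $j$ occurs only
at~$p'$, both in $W$ and in~$W'$. Let $V$ and $V'$ be the subwords of $W$
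and $W'$ between $p$ and~$p'$, inclusive. There is a unique tuple~$S'$,
differing from $S$ at most in coordinate~$j$, such that $V'(S')=V(S)$. It
is obtained by multiplying $S_j$ on one side by a word in the other
generators. So $S\mapsto S'$ is a bijection for fixed $(W,U)$, and
$W'(S')=X$. Let $D$ be $V$ with position $p'$ marked, and let $Y=1$.

If $p'$ does not exist, let $D=W$, let $S'=S$, and let
$Y=W(S)^{-1}W'(S)$.

In both cases $(S,U,D)$ determines $S'$ and~$Y$, and $W'(S')=XY$. Also
$|D|\le\Lambda$. This is clear if $\Lambda=m+1$. Otherwise, an interval of
length $\Lambda$ containing $p$ has three singles, and at least one of
them is eligible to be~$p'$.

Put $\Delta=\ell(S,W)-\ell(S',W')$. Given $(W,U)$, both $S$ and $S'$ are
uniform, so $\phi(W)-\phi(W')=\E(\Delta\mid W,U)$. Jensen's inequality
and~\eqref{eq:nonempty} give
\[
 \E(\phi(W)-\phi(W'))_+^2\le\E\Delta_+^2
 \le2/k+2\log^2(10k^2)\,\E\Lambda^2.
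\]
Sum over the $m$ positions and apply Theorem~\ref{thm:es}. Since
$m\le\sum_jN_j^2$, Lemma~\ref{lem:singles} gives
$\Var\phi(W)=O(m\log^4k)$.
\end{proof}

\section{Upper bounds at Wilson's time}
\label{sec:upper}

\subsection{Many generators}

The following bound is due to Dou and Hildebrand~\cite{DH96} and
Roichman~\cite{Roi96}; see also~\cite{HOT21}. We include its short proof.

\begin{lemma}
\label{lem:many}
Assume \eqref{eq:range} and $n/k\to0$. Fix $\eps>0$, and let
$m=\lceil(1+\eps)n/\log(k/n)\rceil$. Then $\E\tv_S(m)\to0$.
\end{lemma}
\begin{proof}
Choose $\delta>0$ with $(1-\delta)(1+\eps)>1$. Call a word typical if it
has at least $(1-\delta)m$ singles. The expected number of positions that
are not singles is at most $m^2/k=o(m)$. So $W$ is typical with high
probability.

If the index of some single of $W$ is absent from~$W'$, then
$W(S)W'(S)^{-1}$ is uniform. For typical~$W$, this fails with probability
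at most $(m/k)^{(1-\delta)m}$. Eventually $m\le n$, so
\eqref{eq:second} gives
\[
 \sum_{\pi\ne1}d_\pi\E\norm{\hat\nu(\pi)}_\HS^2
 \le|G|\,(m/k)^{(1-\delta)m}\le|G|^{1-(1-\delta)(1+\eps)}\to0.
\]
Apply Lemma~\ref{lem:decomp} with $H=G$.
\end{proof}

\subsection{Logarithmically many generators}

In this subsection we work in continuous time $t=\lambda k$, where
$\lambda$ is fixed and
\begin{equation}\label{eq:middle}
 k\to\infty,\qquad\limsup n/k<h(\lambda).
\end{equation}
The abelian case is known from~\cite{HOT21}, whose entropy method we
follow.

\begin{lemma}
\label{lem:abelian}
If $G$ is abelian and \eqref{eq:middle} holds, then
$\E\tv^c_S(\lambda k)\to0$.
\end{lemma}
\begin{proof}
The exponent sums $M_1,\ldots,M_k$ of the generators in $W$ are
independent copies of an integer variable~$M$. This variable has finite
entropy, and $|\E e^{i\theta M}|=e^{-\lambda(1-\cos\theta)}$. For $q\ge2$,
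let $p_q(a)=\Pr(M\equiv a\bmod q)$. Fourier inversion and convexity give
\[
 p_q(a)\le\frac1q\sum_{j=0}^{q-1}e^{-\lambda(1-\cos(2\pi j/q))}
 \le\frac{1+e^{-2\lambda}}2,
\]
because the cosines average to~0. A distribution whose largest atom is $x$
has entropy at least $\log2$ if $x\le1/2$, and at least
$\eta(x)+\eta(1-x)$ otherwise. Hence $\E(-\log p_q(M))\ge h(\lambda)$.

Fix a small $\delta>0$. Since $0\le-\log p_q(a)\le-\log\Pr(M=a)$, there is
a bound~$B$, independent of~$q$, with
$\E(-\log p_q(M);\,|M|\le B)\ge h(\lambda)-\delta$. Call $W$ typical if
each $a$ with $|a|\le B$ occurs at least $(1-\delta)k\Pr(M=a)$ times among
the~$M_j$. This holds with high probability.

For a character of order~$q$, the right side of~\eqref{eq:second} is the
probability that $W$ and $W'$ are typical and have the same exponent sums
modulo~$q$. For typical~$W$, the conditional probability of this is at
most
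\[
 \prod_jp_q(M_j)\le e^{-(1-\delta)(h(\lambda)-\delta)k}.
\]
For small $\delta$ this is $o(1/|G|)$. Apply Lemma~\ref{lem:decomp} with
$H=G$.
\end{proof}

In higher degree we gain from the random order of the letters. Say that
an index has \emph{class} 0, 1 or~2 in a word if it occurs zero times,
once, or at least twice. Define a matrix indexed by the classes:
\[
 K=\begin{pmatrix}1&0&1\\0&1/2&1\\1&1&1\end{pmatrix}.
\]
The next proof uses the classical evaluation of quadratic words by Schur
orthogonality.

\begin{lemma}
\label{lem:quadratic}
Let $d_\pi\ge2$. Condition on the number of occurrences of each index in
$W$ and in~$W'$, and let $j$ have class $a_j$ in $W$ and class $a'_j$
in~$W'$. Then the conditional expectation satisfies
\[
 \bigl|\E\Tr\pi(W(S)W'(S)^{-1})\bigr|
 \le2(k+1)\,d_\pi\prod_{j=1}^kK(a_j,a'_j).
\]
\end{lemma}
\begin{proof}
If some index occurs exactly once in $WW'^{-1}$, then the value of this
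word is uniform and the expectation is~0. Assume this does not happen. Let
$r$ be the number of indices with $a_j=a'_j=1$, and call these indices
\emph{paired}. The product on the right is~$2^{-r}$, and we may assume
$r\ge1$.

Fix the two words and all generators with unpaired indices. Write
$WW'^{-1}$ around a circle. It has $2r$ paired letters, each with a left
end and a right end. The $2r$ gaps between them contribute fixed unitary
matrices to the trace. For $U$ uniform on~$G$, Schur orthogonality gives
\[
 \E\pi(U)_{pq}\,\pi(U^{-1})_{st}=\delta_{pt}\delta_{qs}/d_\pi.
\]
Also, $\E\pi(U)_{pq}\,\pi(U)_{st}$ is 0 if $\pi$ is not self-dual.
Otherwise it equals $J_{ps}\overline{J_{qt}}/d_\pi$ for a fixed unitary
matrix~$J$.

So averaging over a paired generator either gives~0, or contributes a
factor $1/d_\pi$ and two links between the ends of its two letters. Each
link carries a unitary matrix, and the pattern of the links depends only
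on the signs of the two letters. Every end lies on one gap and one link.
The gaps and links therefore form some number $F$ of disjoint cycles.
Summing over the matrix indices on a cycle gives the trace of a unitary
matrix. Hence the average of the trace over the paired generators has
absolute value at most
\[
 \min\bigl(d_\pi,\ d_\pi^{\,F-r}\bigr)\le d_\pi\,2^{F-r}.
\]

It remains to show that $\E2^F\le2(r+1)$. Fix the signs of all paired
letters and their order in~$W$. This fixes the links and the gaps
inside~$W$. The order of the paired letters in $W'^{-1}$ is uniform, and
we reveal it from left to right. Each step adds a gap from the current
right end to the left end of one of the remaining letters. The current end
is an endpoint of a path of gaps and links, and a cycle closes only if the
other endpoint of that path is chosen. With $i$ letters remaining, this
has probability at most $1/i$. One final gap returns to the start of~$W$.
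Every cycle contains one of these added gaps. Thus
$\E2^F\le2\prod_{i=1}^r(1+1/i)=2(r+1)$.
\end{proof}

\begin{theorem}
\label{thm:middle}
For arbitrary finite groups satisfying~\eqref{eq:middle},
$\E\tv^c_S(\lambda k)\to0$.
\end{theorem}
\begin{proof}
Let $\mu=\mu^c_{S,\lambda k}$, and let $G'$ be the commutator subgroup.
By Lemma~\ref{lem:abelian} for $G/G'$, the expected distance of
$P_{G'}\mu$ from uniform tends to~0. The representations that are
nontrivial on $G'$ are those with $d_\pi\ge2$. By Lemma~\ref{lem:decomp}
and $\sum_\pi d_\pi^2=|G|$, it suffices to find $0\le\nu\le\mu$ of mass
$1-o(1)$ such that
\begin{equation}\label{eq:goal}
 \E\norm{\hat\nu(\pi)}_\HS^2\le d_\pi\,e^{-kh(\lambda)+o(k)}
 \quad\text{uniformly over $\pi$ with }d_\pi\ge2.
\end{equation}

\paragraph{Case 1: ($\lambda\ge1/2$)}
Take $\nu=\mu$. Then $\hat\mu(\pi)=e^A$ with
$A+A^*=2\lambda\sum_j(C(S_j)-I)$. Theorem~\ref{thm:trace} and
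Lemma~\ref{lem:contract} give
$\E\norm{\hat\mu(\pi)}_\HS^2\le d_\pi c(\lambda)^k$.

Pinsker's inequality gives $h(\lambda)\le\log2-e^{-4\lambda}/2$, so
$e^{-h(\lambda)}\ge1/2+e^{-4\lambda}/4$. Therefore
$c(\lambda)\le e^{-h(\lambda)}$ provided that
\[
 16e^{-7\lambda/2}-7e^{-4\lambda}\le2.
\]
The left side is decreasing in~$\lambda$ and is less than $1.84$ at
$\lambda=1/2$. This proves~\eqref{eq:goal}.

\paragraph{Case 2: ($\lambda<1/2$)}
The three classes have probabilities $p_0=e^{-\lambda}$,
$p_1=\lambda e^{-\lambda}$ and $p_2=1-p_0-p_1<0.1$. Call a word typical if
the number of indices of each class~$a$ is within $k^{2/3}$ of $kp_a$.
This holds with high probability. Put
\[
 u_0=\sqrt{p_0},\qquad u_1=\sqrt{2p_1},\qquad u_2=p_2/2.
\]
For a typical word, $\prod_j(u_{a_j}/p_{a_j})=e^{k\kappa/2+o(k)}$, where
\[
 \kappa=2\sum_ap_a\log(u_a/p_a)
       =\eta(p_0)+\eta(p_1)+p_1\log2-2p_2\log2.
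\]
Insert this product for both $W$ and $W'$, and then drop the requirement
that they be typical. By \eqref{eq:second}, Lemma~\ref{lem:quadratic} and
the independence of the classes,
\[
 \E\norm{\hat\nu(\pi)}_\HS^2\le d_\pi\,e^{-k\kappa+o(k)}Q^k,
 \qquad Q=\sum_{a,a'}K(a,a')u_au_{a'}.
\]
Since $\sqrt{p_0}+\sqrt{2p_1}\le\sqrt3$,
\[
 Q=p_0+p_1+p_2\bigl(\sqrt{p_0}+\sqrt{2p_1}\bigr)+p_2^2/4\le1+0.76\,p_2.
\]
Also $p_2/p_1=(e^\lambda-1-\lambda)/\lambda\le0.3$. Hence
\begin{align*}
 \kappa-\log Q&\ge\eta(p_0)+\eta(p_1)+p_1\log2-2.15\,p_2\\
              &\ge\eta(p_0)+\eta(p_1)+0.04\,p_1.
\end{align*}

We compare this with $h(\lambda)=\eta(p)+\eta(1-p)$, where
$p=e^{-\lambda}\sinh\lambda$. Since $1-p\ge p_0\ge1/e$, we have
$\eta(1-p)\le\eta(p_0)$. Next, $0\le p-p_1\le0.17\lambda^2p_1$, and
$\eta'(p_1)=\log(1/\lambda)+\lambda-1\le\log(1/\lambda)$. By concavity,
and since $\lambda^2\log(1/\lambda)\le1/(2e)$,
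\[
 \eta(p)\le\eta(p_1)+0.17\,\lambda^2\log(1/\lambda)\,p_1
        \le\eta(p_1)+0.04\,p_1.
\]
So $\kappa-\log Q\ge h(\lambda)$, which proves~\eqref{eq:goal}.
\end{proof}

\section{Cutoff in every finite group}
\label{sec:cutoff}

\subsection{Overview of proof}

Every sequence satisfying~\eqref{eq:range} has a subsequence that falls
under one of three cases. In Case~1, $k$ is so large that the known bounds
meet. In Case~2 the walk has a spectral gap, and
Theorem~\ref{thm:variance} shows that it mixes just when its average
entropy comes close to $\log|G|$. In Case~3, the quotient $\Z_2^b$ is so
large that it alone controls the mixing time.

In each case we exhibit a time $\tau\to\infty$ at which there is cutoff. A
Poisson variable with mean $t\to\infty$ is $(1+o(1))t$ with high
probability. So the upper bound in continuous time always follows from the
upper bound in discrete time. We check the lower bound for both.

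\subsection{Proof}

\paragraph{Case 1: ($\log k\ge n^{1/10}$)}
Let $\tau=n/\log k$. Here $n/k\to0$ and $\log(k/n)\sim\log k$, so
Lemma~\ref{lem:many} gives the upper bound. At most $(2k+1)^m$ elements
can be reached within $m$ steps. This is $o(|G|)$ for
$m\le(1-\eps/2)\tau$, which gives both lower bounds.

\paragraph{Case 2: ($\log k<n^{1/10}$, and $k-b\ge\beta k$ for a fixed
$\beta>0$)}
Let $\gamma$ be as in Theorem~\ref{thm:gap}, and put
\[
 m_0=\lceil2n/\gamma\rceil,\qquad w=\sqrt n\,\log^3k\le n^{4/5}.
\]
Since $m_0=O(k)$, Theorem~\ref{thm:variance} and Chebyshev's inequality
give
\begin{equation}\label{eq:conc}
 \max_{m\le m_0}\Pr\bigl(|\ell_m-\E\ell_m|>w\bigr)=O(1/\log^2k)\to0.
\end{equation}
By Theorem~\ref{thm:gap}, with high probability
$\mu_{S,m_0}(g)\le1/|G|+(1-\gamma)^{m_0}\le2/|G|$ for all~$g$. In that
case $\ell_{m_0}\ge n-\log2$. Together with~\eqref{eq:conc}, this shows
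that eventually $\E\ell_{m_0}\ge n-2w$. Define
\[
 \tau=\min\{m\colon\ \E\ell_m\ge n-2w\}\le m_0.
\]
Since $\ell_m\le m\log(2k)$, eventually $\tau\ge n^{9/10}/2$. Hence
$w=o(\tau)$.

For the lower bound, let
\[
 B_S=\{g\colon\ \mu_{S,m}(g)\ge e^w/|G|\text{ for some }m<\tau\}.
\]
Then $|B_S|\le\tau e^{-w}|G|=o(|G|)$. For $m<\tau$, we have
$\ell_m\le n-w$ with high probability by~\eqref{eq:conc}, uniformly
in~$m$. On that event, the position after $m$ steps lies in~$B_S$. By the
uniformity, the same holds for an independent random number of steps that
is less than $\tau$ with high probability. This gives both lower bounds.

For the upper bound, let $\nu$ be the restriction of $\mu_{S,\tau}$ to the
elements of probability at most $e^{3w}/|G|$. Its expected mass is
$\Pr(\ell_\tau\ge n-3w)=1-o(1)$, and $|G|\,\norm\nu^2\le e^{3w}$. Let
$s=\lceil2w/\gamma\rceil$. Apply Lemma~\ref{lem:decomp} with $H=G$ to
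$\nu*\mu_{S,s}\le\mu_{S,\tau+s}$. By Theorem~\ref{thm:gap}, with high
probability the sum in that lemma is at most
$(1-\gamma)^{2s}e^{3w}\le e^{-w}$. So $\tv_S(\tau+s)\to0$ in probability,
and $s=o(\tau)$.

\paragraph{Case 3: ($k-b=o(k)$)}
Let $\rho=k-b$. Then $\rho\ge k-\log_2|G|\to\infty$. Put
$\tau=(k/4)\log(k/\rho)$, so that $\tau/k\to\infty$. By
Theorem~\ref{thm:gap} and Lemma~\ref{lem:decomp}, with high probability
\[
 \norm{\mu_{S,m}-P_{G^2}\,\mu_{S,m}}_1\le\sqrt{|G|}\,(1-1/80)^m
 \quad\text{for all }m.
\]
For $m\ge\tau$ this tends to~0. Passing to a quotient cannot increase the
distance from uniform. So it suffices to prove cutoff at $\tau$ for the
induced walk on~$\Z_2^b$, whose generators are again independent and
uniform. This is Wilson's setting~\cite{Wil97}, and we give the short
argument.

The position in $\Z_2^b$ is determined by $S$ and the vector $V\in\Z_2^k$
of parities of $N_1,\ldots,N_k$. Let $V'$ be an independent copy of~$V$.
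For a nontrivial character, \eqref{eq:second} with all words typical
equals $\Pr(V=V')$. Fourier analysis on $\Z_2^k$ gives
\[
 2^b\Pr(V=V')=2^{-\rho}\sum_{i=0}^k\binom ki(1-2i/k)^{2m}
 \le2^{1-\rho}\exp(ke^{-4m/k}).
\]
For $m\ge(1+\eps)\tau$ we have
$ke^{-4m/k}\le\rho(\rho/k)^\eps=o(\rho)$. The right side tends to~0, and
Lemma~\ref{lem:decomp} gives the upper bound.

For the lower bound, take the time $m=\lfloor(1-\eps)\tau\rfloor$, and let
$Z=\sum_j(-1)^{V_j}$. Its mean is $k\theta$, where $\theta=(1-2/k)^m$ in
discrete time and $\theta=e^{-2m/k}$ in continuous time. In both cases
$k\theta^2/\rho\to\infty$. Distinct summands have covariance
$(1-4/k)^m-\theta^2\le0$ in discrete time, and they are independent in
continuous time. So $\Var Z\le k$, and $Z\ge k\theta/2$ with high
probability. By Hoeffding's inequality, only
$2^ke^{-k\theta^2/8}=o(2^b)$ vectors $V$ can satisfy this. Both lower
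bounds follow.

\bigskip
These three cases give the main theorem.

\begin{theorem}
\label{thm:main}
Let $(G,k)$ be any sequence of finite groups and integers with
$k-\log_2|G|\to\infty$ and $\log k=o(\log|G|)$. Then the random walk
driven by $k$ independent uniform elements of~$G$, directed or undirected,
has cutoff at time $t_*(G,k)$, in both discrete and continuous time.
\end{theorem}
\begin{proof}
Every subsequence has a further subsequence that falls under one of the
three cases. Along it there is cutoff at some time~$\tau$, and then
$t_*(G,k)\sim\tau$ by the definition of~$t_*$. So every subsequence has a
further subsequence with cutoff at $t_*(G,k)$. The same therefore holds
for the whole sequence.
\end{proof}

\begin{remark}
In Case~2, the transition takes place within
$O(\sqrt{\log|G|}\,\log^3k)$ steps of a time that does not depend on~$S$.
This covers every group when
$(1+\eps)\log_2|G|\le k\le(\log|G|)^{O(1)}$.
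\end{remark}

\section{The slowest group}
\label{sec:wilson}

\begin{theorem}
\label{thm:wilson}
Under the hypotheses of Theorem~\ref{thm:main},
\[
 t_*(G,k)\le(1+o(1))\,T(k,|G|),
\]
with asymptotic equality for elementary abelian 2-groups. Consequently,
if $|G|\le2^d$, then $t_*(G,k)\le(1+o(1))\,t_*(\Z_2^d,k)$.
\end{theorem}
\begin{proof}
By passing to subsequences, assume that $n/k\to\alpha\in[0,\log2]$ and
that one of the three cases of Section~\ref{sec:cutoff} holds. We
use~\eqref{eq:T}.

If $\alpha=0$, the bound is Lemma~\ref{lem:many}.

If $0<\alpha<\log2$, fix $\lambda>h^{-1}(\alpha)$.
Theorem~\ref{thm:middle} gives $\E\tv^c_S(\lambda k)\to0$. The lower bound
in continuous time from Theorem~\ref{thm:main} then forces
$t_*\le(1+o(1))\lambda k$. Let $\lambda$ decrease to $h^{-1}(\alpha)$.

If $\alpha=\log2$, then $T(k,|G|)/k\to\infty$, and Case~1 does not occur.
In Case~2, $t_*=O(k)$. In Case~3, $t_*\sim(k/4)\log(k/(k-b))$, and
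$b\le\log_2|G|$. This completes the proof of the bound.

The matching lower bound for $G=\Z_2^b$ is Wilson's~\cite{Wil97}. For
$\alpha=\log2$ it is Case~3. For $\alpha<\log2$, the ratio $\lambda_*=T/k$
is bounded. Take the time $\lfloor(1-\eps)T\rfloor$, and put
$p=(1-e^{-2(1-\eps)\lambda_*})/2$. The weight of the parity vector $V$ has
mean $(1+o(1))pk\to\infty$, and its variance is at most its mean. So with
high probability $V$ lies in a set of
$\exp\bigl((1+o(1))\,k\,h((1-\eps)\lambda_*)\bigr)$ vectors. The ratio
$h((1-\eps)\lambda)/h(\lambda)$ is bounded away from~1 for
bounded~$\lambda$, and $kh(\lambda_*)=n$. Hence this set has size
$o(|G|)$, which gives the lower bound.

For the last assertion, let $d_0=\lceil\log_2|G|\rceil\le d$. The pairs
$(\Z_2^{d_0},k)$ satisfy~\eqref{eq:range}, and $\Z_2^{d_0}$ is a quotient
of~$\Z_2^d$. Therefore
\[
 T(k,|G|)\le T(k,2^{d_0})\sim t_*(\Z_2^{d_0},k)\le t_*(\Z_2^d,k).
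 \qedhere
\]
\end{proof}

\section{Conclusion}

Once $k$ is large enough for random elements to generate every group of a
given order, they also produce cutoff in every such group, as long as the
mixing time diverges. Elementary abelian 2-groups are asymptotically the
slowest. The proofs use only basic representation theory, and no structure
theory of finite groups.

Two questions are left open. First, Theorem~\ref{thm:main} locates the
cutoff through the average entropy of the walk, and it would be desirable
to have a formula in terms of~$G$. Second, many groups are generated by
far fewer than $\log_2|G|$ random elements, and one may ask for cutoff
there too, as in~\cite{HOT21}. The argument of Case~2 applies unchanged
for $k\ge\eps\log|G|$ whenever the second conclusion of
Theorem~\ref{thm:gap} is known to hold. For much smaller~$k$, the walk
uses every generator many times before it mixes. The word then has no
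singles, and the coordinates of Section~\ref{sec:subwords} are not
available.

\end{document}
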